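\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Deep Boltzmann machines with finite connectivity:\\ a Pirogov--Sinai theory for quenched noise.}
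\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deep Boltzmann machines with finitely many connections per unit are considered on the lattice $\Z^d$. Their weights are the sum of a deterministic signal, which stores finitely many patterns, and of a weak quenched noise. For $d\geq3$ the low temperature phase diagram of the noiseless machine is proved to survive. At every small value of the biases some pattern is retrieved at arbitrary depth, any set of patterns can be made to coexist, and the transitions among them are of first order. No symmetry is required of the signal or of the noise. The result covers all finite range spin systems with finitely many periodic ground states and a Peierls condition, and it is the converse in $d\geq3$ of the rounding theorem of Aizenman and Wehr. As a further application, the random bond Potts model with many states is proved to have a latent heat in $d\geq3$.
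\end{abstract}

\section{Introduction and results}

A deep Boltzmann machine [DBM] is a spin system arranged in layers, with interactions between consecutive ones \cite{SH}. It can carry a pattern through arbitrarily many layers only if it has more than one equilibrium state. Alberici, Contucci and Mingione \cite{ACM} studied the DBM at arbitrary depth under two simplifications: consecutive layers are fully connected, and the weights are pure Gaussian noise. The fully connected model with a signal was solved on the Nishimori line in \cite{ACCM}. The limiting pressure of non-convex mean-field spin glasses has now been identified in general \cite{CIM,BM,CHI}.

In this paper each unit has a fixed number of neighbours, and the weights are the sum of a signal and of a weak quenched noise. The units lie on $\Z^d$, so that $d=3$ describes a stack of two-dimensional layers. We ask whether the patterns stored by the signal survive the noise.

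This is an old problem in the theory of disordered systems. Without noise the phase diagram is given by Pirogov--Sinai theory \cite{PS,Za84}, which needs no symmetry among the patterns. Imry and Wortis \cite{IW}, following Imry and Ma \cite{IM}, asked when a first order transition survives quenched impurities. Aizenman and Wehr \cite{AW} proved that it is rounded in $d\leq2$. For weak disorder in $d\geq3$ it is expected to persist \cite{IW,HB,CJ}.

Persistence was proved for the random field Ising model by Imbrie \cite{Imb} at zero temperature and by Bricmont and Kupiainen \cite{BK} at low temperature. Ding and Zhuang \cite{DZ} found a short proof which also covers the random field Potts model; see \cite{DLX,CZLZ} for developments. These works use a symmetry which exchanges the phases and preserves the law of the disorder. The symmetry locates the transition and makes the volume terms cancel in the Peierls argument. Without it the position of the transition is unknown, and it receives contributions from rare regions of every size. An approach to the general case was proposed by Zahradn\'ik \cite{Za93}, but we know of no complete proof.

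Our first result, Theorem \ref{main}, removes the symmetry assumption. For $d\geq3$, low temperature and weak noise, at every value of the biases in a fixed neighbourhood of zero some pattern gives rise to a Gibbs state close to it. Every coexistence point of the noiseless phase diagram has a nearby counterpart, where the gradient of the quenched pressure jumps. The noise may enter any local term of the Hamiltonian, and only one of its moments has to be small.

The proof is carried out for abstract contour models, so it also applies to transitions driven by entropy. Our second result, Theorem \ref{potts}, is that the first order transition of the Potts model with many states \cite{KS,LMMRS} survives weak bond disorder in $d\geq3$. Both results need a signal which dominates the noise. They say nothing about the spin glass phase of a finitely connected machine with pure noise weights.

Several ingredients are classical: truncated pressures and the distinction between small and large contours \cite{Za84}, a hierarchy of rare bad regions \cite{FI}, coarse graining by majority \cite{Cha,FFS}, and disagreement paths \cite{vdB}. The symmetry is replaced by an approximation, at each scale, of the logarithm of the partition function by a sum of local functions of the noise. The fluctuations of these sums need to be tested only on cubes. The probability that a test fails can be estimated with no knowledge of the phases.

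The paper is organised as follows. Section \ref{sec:def} introduces the DBM and the contour models. In Section \ref{sec:diagram} we deduce the phase diagram from a theorem on contour models. In Section \ref{sec:good} we reduce this theorem to an induction over scales, which is carried out in Sections \ref{sec:loc} and \ref{sec:step}. Section \ref{sec:potts} deals with the Potts model. Appendix \ref{sec:app} collects standard facts on contours.

\section{Definitions}\label{sec:def}

Let $d\geq3$. Distances on $\Z^d$ are taken in the maximum norm and $B(x,R)$ is the closed ball. Two sites are \emph{adjacent} if their distance is $1$, and connectedness refers to this adjacency. For $U\subset\Z^d$ we set $U^\circ\equiv\{x: B(x,1)\subset U\}$. For a function $g$ on the sites we write $g(U)\equiv\sum_{x\in U}g_x$.

Each site carries a spin $\sigma_x$ in a finite set $S\supset\{1,\dots,r\}$. The constant configurations $q=1,\dots,r$ are the \emph{patterns}. A site $x$ is \emph{$q$-correct} if $\sigma=q$ on $B(x,1)$, and \emph{incorrect} if this holds for no pattern.

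The \emph{signal} is a function $\Phi:S^{B(0,1)}\to\R$ which vanishes on the patterns and satisfies the Peierls condition
\be\label{peierls}
\sum_{x}\Phi\big(\sigma_{B(x,1)}\big)\,\geq\,2\,\#\{\text{incorrect sites of }\sigma\}
\ee
for every $\sigma$ equal to a pattern outside a finite set. The \emph{noise} is a family $(V_x)_{x\in\Z^d}$ of i.i.d. random functions on $S^{B(0,1)}$. We set $\xi_x\equiv\max|V_x|$ and assume $\E\,\xi_0<\infty$.

\begin{definition}
Given the biases $h\in\R^r$, the Hamiltonian of the DBM is
\be\label{H}
H(\sigma)\,\equiv\,\sum_x\Big(\Phi\big(\sigma_{B(x,1)}\big)+V_x\big(\sigma_{B(x,1)}\big)-\sum_{q=1}^r h_q\,\mathbf 1(\sigma_x=q)\Big)\;.
\ee
For a cube $\Lambda$, let $\mu_\Lambda^q$ be the Gibbs measure at inverse temperature $\beta$ with $\sigma=q$ outside $\Lambda^\circ$. Let $Z^q(\Lambda)$ be its partition function, with the sum in \eqref{H} restricted to $x\in\Lambda$.
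\end{definition}

\begin{definition}
The quenched pressure, divided by $\beta$, is
\be
p(h)\,\equiv\,\lim_{\Lambda\uparrow\Z^d}\frac1{\beta|\Lambda|}\,\E\log Z^q(\Lambda)\;.
\ee
It is convex in $h$ and does not depend on $q$.
\end{definition}

\begin{remark}
Consider any periodic finite range Hamiltonian with finitely many periodic ground states and a Peierls condition. It takes the above form after the sites are grouped into blocks and the energy is rescaled. The simplest DBM in this class has $S=\{1,\dots,r\}$ and, up to a constant factor,
\be
H(\sigma)\,=\,-\sum_{\langle x,y\rangle}\Big(J(\sigma_x,\sigma_y)+\epsilon\,g_{xy}(\sigma_x,\sigma_y)\Big)-\sum_x h_{\sigma_x}\;.
\ee
Here the sum runs over nearest neighbour bonds, $J(q,q)=0>J(q,q')$ for $q\neq q'$, and the $g_{xy}(q,q')$ are i.i.d. standard Gaussian variables. The layers are the level sets of $x_1+\dots+x_d$. For a generic $J$ no symmetry relates the patterns.
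\end{remark}

We now introduce the abstract setting. A \emph{labelling} is a map $\eta:\Z^d\to\{1,\dots,r,*\}$, equal to some $q\neq*$ outside a finite set, such that adjacent sites not labelled $*$ have the same label. A \emph{contour} $\gamma$ is a connected component of $\{\eta=*\}$, together with the labels of the sites adjacent to it. In each component $A$ of $\Z^d\setminus\gamma$ these sites have a common label $q(A)$ (see the Appendix). The \emph{type} of $\gamma$ is the label of the unbounded component, and $\Int\gamma$ is the union of the bounded ones. A contour is \emph{external} if it lies in the interior of no other.

\begin{definition}\label{def:contour}
A \emph{random contour model} consists of $\beta\geq1$, $h\in[-\frac18,\frac18]^r$ and random variables $\xi_x$, $\theta^q_x$, $\rho(\gamma)$ such that
\be\label{axioms}
|\theta_x^q-h_q|\,\leq\,\xi_x\;,\qquad 0\,\leq\,\rho(\gamma)\,\leq\,e^{-\beta|\gamma|+\beta\xi(\gamma)}\;.
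\ee
These variables are translation covariant functions of an i.i.d. field on $\Z^d$. They depend only on its values within distance $1$ of $x$ and of $\gamma$ respectively. For a finite $\Lambda$ with connected complement we set
\be\label{Zq}
Z^q(\Lambda)\,\equiv\sum_{\eta\,=\,q\text{ outside }\Lambda^\circ}\ \prod_{\gamma\text{ contour of }\eta}\!\!\rho(\gamma)\prod_{x\in\Lambda,\ \eta_x\neq*}e^{\beta\theta_x^{\eta_x}}
\ee
and we denote by $\nu^q_\Lambda$ the associated probability measure.
\end{definition}

\begin{remark}\label{rk:spin}
For $\beta\geq1+2\log|S|$ and $h\in[-\frac18,\frac18]^r$ the DBM is a random contour model. Give the label $q$ to the $q$-correct sites and $*$ to the incorrect ones, and set $\theta^q_x=h_q-V_x(q)$. Let $\rho(\gamma)$ be the sum, over the configurations having $\gamma$ as their only contour, of the Boltzmann factor of the terms $x\in\gamma$ in \eqref{H}. There are at most $|S|^{|\gamma|}$ such configurations, so \eqref{peierls} implies \eqref{axioms}.
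\end{remark}

\section{The phase diagram of the DBM}\label{sec:diagram}

In this section we describe the phase diagram for biases in $\mathcal H\equiv(-\frac18,\frac18)^r$. Let $e_1,\dots,e_r$ be the canonical basis of $\R^r$, and set once and for all
\be
a\equiv100\,d^3\;,\qquad M\equiv100\,a^2d\;.
\ee

\begin{theorem}\label{main}
Let $d\geq3$ and $0<\delta<\frac1{80r}$. There exist $\beta_0,\varepsilon>0$, depending only on $d$, $|S|$ and $\delta$, such that the following holds if $\beta\geq\beta_0$ and $\E\,\xi_0^M\leq\varepsilon$. To every $h\in\mathcal H$ one can associate a non-empty set $\cS(h)$ of patterns with these properties.
\begin{itemize}
\item[i)] If $q\in\cS(h)$, then for every cube $\Lambda$ and every site $x$
\be\label{retrieval}
\E\,\mu^q_\Lambda(\sigma_x\neq q)\,\leq\,\delta\;.
\ee
There is a translation covariant Gibbs measure $\mu^q$ on $\Z^d$ with the same bound.
\item[ii)] The subdifferential $\partial p(h)$ is at Hausdorff distance at most $2\delta$, in the $\ell^1$ norm, from the convex hull of $\{e_q:q\in\cS(h)\}$.
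\item[iii)] If $q\in\cS(h)$, then $h_q\geq\max h-\delta$. Conversely, let $h^0\in[-\frac1{10},\frac1{10}]^r$ and let $\cS$ be a non-empty set of indices at which $h^0$ is maximal. Then $\cS(h)=\cS$ for some $h$ with $\|h-h^0\|_1\leq2r\delta$.
\item[iv)] For all $q,q'$ the set $\{h: q,q'\in\cS(h)\}$ is closed in $\mathcal H$. The difference $v$ of any two of its points satisfies $|v_q-v_{q'}|\leq4\delta\|v\|_\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
By the ergodic theorem the measures $\mu^q$, $q\in\cS(h)$, are almost surely distinct. Taking $h^0=0$ in \textit{iii)} gives a point where all $r$ patterns coexist. By \textit{ii)} the pressure is not differentiable wherever two patterns coexist, and by \textit{iv)} their coexistence set lies on a Lipschitz hypersurface. The assumption $d\geq3$ is needed: if the noise includes independent Gaussian biases, then $p$ is differentiable in $d\leq2$ \cite{AW}.
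\end{remark}

The proof of Theorem \ref{main} relies on the following

\begin{theorem}\label{contour}
For every $d\geq3$, $r\geq1$ and $\delta>0$ there exist $\beta_0,\varepsilon>0$ with the following property. Every random contour model with $\beta\geq\beta_0$ and $\E\,\xi_0^M\leq\varepsilon$ has a label $q$ such that $h_q\geq\max h-\delta$ and
\be
\E\,\nu^q_\Lambda(\eta_x\neq q)\,\leq\,\delta\qquad\text{for every cube $\Lambda$ and every site $x$.}
\ee
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cS(h)$ be the set of patterns $q$ such that $h_q\geq\max h-\delta$ and \eqref{retrieval} holds for all $\Lambda$ and $x$. It is non-empty by Theorem \ref{contour} and Remark \ref{rk:spin}. The sets $C_q\equiv\{h:q\in\cS(h)\}$ are closed in $\mathcal H$, because the left hand side of \eqref{retrieval} is continuous in $h$.

i) Average the joint law of $(V,\sigma)$ under $\mu_\Lambda^q$ over the translations by the sites of $\Lambda$, and take a limit point as $\Lambda\uparrow\Z^d$. The conditional law of $\sigma$ given $V$ is the required Gibbs measure.

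ii) The gradient of the finite volume pressure is the vector of the mean densities of the spin values $1,\dots,r$. Hence for $h\in C_q$ there is a subgradient of $p$ at $h$ within $2\delta$ of $e_q$. Conversely, $\partial p(h)$ is the convex hull of the limits of $\nabla p(h')$ along points of differentiability $h'\to h$ \cite[Theorem 25.6]{Roc}. For $h'$ near $h$ we have $\emptyset\neq\cS(h')\subset\cS(h)$, so each such gradient is within $2\delta$ of some $e_q$ with $q\in\cS(h)$.

iii) Consider the simplex of points $h=h^0+v$, where $v\geq0$ is supported in $\cS$ and $\sum_qv_q=2r\delta$. On it $\max h\geq\max h^0+2\delta$, so $q\in\cS(h)$ forces $v_q>0$. Thus every face is covered by the closed sets $C_q$ attached to its vertices. By the Knaster--Kuratowski--Mazurkiewicz lemma, the sets $C_q$, $q\in\cS$, have a common point in the simplex.

iv) Let $h,h'\in C_q\cap C_{q'}$ and $v=h-h'$. Take a subgradient at $h$ close to $e_q$ and one at $h'$ close to $e_{q'}$. Monotonicity of $\partial p$ gives $v_q-v_{q'}\geq-4\delta\|v\|_\infty$. Exchanging $q$ and $q'$ concludes the proof.
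\end{proof}

\section{Truncated pressures and good sites}\label{sec:good}

In this section we fix a random contour model and reduce Theorem \ref{contour} to an inductive statement. Constants $C,c>0$ depend only on $d$ and $r$. We first choose a large power of two $L_0$, depending on $d,r,\delta$. We then choose $\beta_0$ large and $\varepsilon\leq1$ small, depending on $L_0$. The scales are
\be\label{scales}
L_{k+1}\equiv L_k^{\,a}\;,\qquad m_k\equiv L_k^{6d}\;,\qquad R_k\equiv L_k^{7d^2}\;,\qquad \tau_k\equiv L_{k+1}^{-2d}\;.
\ee

The weight of a contour $\gamma$ of type $q$ is
\be\label{w}
w(\gamma)\,\equiv\,\rho(\gamma)\,e^{-\beta\theta^q(\gamma)}\prod_A\frac{Z^{q(A)}(A)}{Z^q(A)}\;,
\ee
where $A$ runs over the components of $\Int\gamma$. For any finite set $D$, let $\Xi^q(D)$ be the sum of $\prod w(\gamma)$ over the families of contours of type $q$ contained in $D$ and at mutual distance at least $2$. It is the partition function of a hard-core gas of contours, and (see the Appendix)
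\be\label{polymer}
Z^q(\Lambda)\,=\,e^{\beta\theta^q(\Lambda)}\;\Xi^q(\Lambda^\circ)\;.
\ee
If $D$ is a cube, counting the labellings in \eqref{Zq} gives the rough bound
\be\label{rough}
0\,\leq\,\log\Xi^q(D)\,\leq\,C\beta\,\big(|D|+\xi(D)\big)\;.
\ee

Order $\Z^d$ lexicographically and set $D_{\geq x}\equiv\{y\in D:y\geq x\}$ and $D_{>x}\equiv D_{\geq x}\setminus\{x\}$.

\begin{definition}
Set $\psi^{q,0}_x\equiv h_q$ and, for $k\geq1$,
\be\label{psi}
\psi_x^{q,k}\,\equiv\,\theta^q_x+\frac1\beta\log\frac{\Xi^q\big(B(x,R_{k-1})_{\geq x}\big)}{\Xi^q\big(B(x,R_{k-1})_{>x}\big)}\;.
\ee
The \emph{truncated pressures} are $f^q_k\equiv\E\,\psi_0^{q,k}$. The sets of \emph{surviving labels} are $\cQ_0\equiv\{1,\dots,r\}$ and
\be\label{Qk}
\cQ_{k+1}\,\equiv\,\big\{q\in\cQ_k:\ f_k^q\geq\bar f_k-L_{k+1}^{-2}\big\}\;,\qquad \bar f_k\equiv\max_{q\in\cQ_k}f_k^q\;.
\ee
\end{definition}

The sets $\cQ_k$ are deterministic, non-empty and decreasing. A \emph{dyadic cube} of side $\ell\in\{1,2,4,\dots\}$ is a translate of $\{0,\dots,\ell-1\}^d$ by a vector in $\ell\Z^d$.

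\begin{definition}
A site $x$ is \emph{$0$-good} if $\xi_x\leq\tau_0/2$. For $k\geq1$ it is \emph{$k$-good} if the ball $B=B(x,5L_k^4)$ has the following properties, where \emph{bad} means not good.
\begin{itemize}
\item[(G1)] The $(k-1)$-bad sites of $B$ can be covered by $4a$ balls of radius $12L_{k-1}^4$.
\item[(G2)] $\xi_y\leq L_{k-1}$ for all $y\in B$.
\item[(G3)] For every dyadic cube $b\subset B$ of side $\ell\in(L_{k-1},L_k]$, every $q$ and every $i\leq k-1$,
\be
\Big|\sum_{y\in b}\big(\psi_y^{q,i}-f_i^q\big)\Big|\,\leq\,\ell^{\,d-5/4}\;.
\ee
\end{itemize}
We denote by $\cD_k$ the union of the balls $B(y,m_k)$ over the $k$-bad sites $y$.
\end{definition}

\begin{lemma}\label{prob}
For every $k\geq0$, a given site is $k$-bad with probability at most $L_k^{-10ad}$.
\end{lemma}

\begin{proof}
For $k=0$ this follows from Markov's inequality if $\varepsilon$ is small. Let $k\geq1$. By induction, whether $x$ is $k$-good depends only on the noise in $B(x,6L_k^4)$. If (G1) fails, then $B$ contains $4a$ sites which are $(k-1)$-bad and at mutual distance larger than $12L_{k-1}^4$. By independence this has probability at most
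\be
\big(C L_k^{4d}\,L_{k-1}^{-10ad}\big)^{4a}\,\leq\,C\,L_k^{-24ad}\;.
\ee

In (G3) we may assume $i\geq1$. Set $R=R_{i-1}$, so that $R^{3d/2}\leq L_{k-1}^{1/8}\leq\ell^{1/8}$. The variables $\psi^{q,i}_y$ have range of dependence at most $CR$, and $L^M$ norm at most $CR^d$ by \eqref{rough}. Split $b$ into $CR^d$ classes of independent variables and apply the Marcinkiewicz--Zygmund inequality to each class. This gives
\be\label{imryma}
\Big\|\sum_{y\in b}\big(\psi_y^{q,i}-f_i^q\big)\Big\|_M\,\leq\,C\,R^{3d/2}\,\ell^{\,d/2}\,\leq\,C\,\ell^{-1/8}\,\ell^{\,d-5/4}\;.
\ee
The last inequality uses $d\geq3$: it is the Imry--Ma comparison. By Markov's inequality and a union bound, (G2) or (G3) fails with probability at most $CL_k^{5d}L_{k-1}^{-M/8}\leq L_k^{-11ad}$.
\end{proof}

\begin{definition}
A contour is \emph{stable} if $w(\gamma)\leq e^{-\beta|\gamma|/2}$. For $k\geq1$ it is \emph{$k$-small} if $\diam\gamma\leq L_k$. No contour is $0$-small.
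\end{definition}

\begin{proposition}\label{ind}
Let $k\geq0$, $q\in\cQ_k$, and let $x$ be a $k$-good site. Every unstable $k$-small contour of type $q$ which meets $B(x,L_k)$ is contained in $B(y,m_j)$ for some $j<k$ and some $j$-bad site $y$.
\end{proposition}

The proposition is empty for $k=0$. The inductive step occupies the next two sections.

\begin{proof}[Proof of Theorem \ref{contour}]
Choose $q\in\bigcap_k\cQ_k$. Since $q\in\cQ_1$, we have $h_q\geq\max h-L_1^{-2}$.

Let $\gamma$ be an unstable contour of type $q$. Choose $k$ such that $\gamma$ is $k$-small, and a site $z\in\gamma$. If $z$ is $k$-bad then $\gamma\subset B(z,m_k)$, and otherwise Proposition \ref{ind} applies. In both cases $\gamma\cup\Int\gamma\subset\bigcup_j\cD_j$.

If $\eta_x\neq q$, then $x\in\gamma\cup\Int\gamma$ for some external contour $\gamma$. A given contour is external with $\nu^q_\Lambda$-probability at most $w(\gamma)$. Therefore, by Lemma \ref{prob},
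\be
\E\,\nu^q_\Lambda(\eta_x\neq q)\,\leq\,\sum_{j\geq0}C\,m_j^d\,L_j^{-10ad}+\sum_{n\geq1}C^ne^{-\beta n/2}\,\leq\,\delta\;.
\ee
\end{proof}

\section{Locality of the truncated pressures}\label{sec:loc}

In this section and the next we fix $k\geq0$ and assume Proposition \ref{ind} at all levels up to $k$. We first show that the gas of small contours depends weakly on distant boundaries.

\begin{definition}
The \emph{rank} of a $k$-bad site is $k$. The rank of a $k$-good site $x$ is the largest $j<k$ such that $B(x,R_j)$ contains a $j$-bad site, or $-1$ if there is no such $j$.
\end{definition}

A site of rank $j$ is $i$-good for all $j<i\leq k$. Applying (G1) at level $j+1$ around one site of rank $j$, we find for $0\leq j<k$ that
\be\label{sparse}
\text{a ball of radius $2L_{j+1}^4$ contains at most $CR_j^d$ sites of rank $j$.}
\ee

Let $n\leq k$ and $q\in\cQ_n$. Let $\Xi^q_n$ be the partition function $\Xi^q$ restricted to $n$-small contours. For a finite set $D$ define
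\be
u_x(D)\,\equiv\,\frac1\beta\log\frac{\Xi^q_n(D)}{\Xi_n^q(D\setminus\{x\})}\;,\qquad \psi_x(D)\,\equiv\,\theta_x^q+u_x(D_{\geq x})\;.
\ee
Thus $e^{-\beta u_x(D)}$ is the probability that no contour of the gas covers $x$. Moreover
\be\label{ubound}
0\,\leq\,\beta\,u_x(D)\,\leq\,\log\Big(1+\sum_{\gamma\ni x}w(\gamma)\Big)\,\leq\,\log\Xi^q\big(B(x,L_n)\big)\;,
\ee
where the sum is over $n$-small contours of type $q$. For $1\leq i\leq n$ every contour in $B(x,R_{i-1})$ is $n$-small, so $\psi_x^{q,i}=\psi_x(B(x,R_{i-1}))$.

\begin{lemma}\label{local}
Let $x$ have rank $j$ and let $D$ be finite.
\begin{itemize}
\item[i)] If $j=-1$, then $u_x(D)\leq\tau_0/2$. If $0\leq j<k$, then $u_x(D)\leq R_j/100$.
\item[ii)] Let $j<i\leq n$, and assume that $i=0$ or $B(x,R_{i-1})\subset D$. Then
\be\label{loc}
\big|\psi_x(D)-\psi_x^{q,i}\big|\leq\tau_i\;,\qquad \big|\psi^{q,n}_x-\psi_x^{q,i}\big|\leq\tau_i\;.
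\ee
\end{itemize}
\end{lemma}

\begin{proof}
i) The stable contours contribute at most $Ce^{-\beta/2}$ to the sum in \eqref{ubound}. We claim that the unstable ones lie in $B(x,2m_j)$, and that there are none if $j=-1$. For $j\geq n$ this holds because they are $n$-small. For $j<n$ the site $x$ is $n$-good, and the claim follows from Proposition \ref{ind} at level $n$ and the definition of rank. For $j\geq0$ the site $x$ is $(j+1)$-good, so \eqref{rough} and (G2) give $u_x(D)\leq CL_jm_j^d\leq R_j/100$.

ii) The second inequality is trivial for $n=0$, and otherwise it is a particular case of the first. For $i=0$ the first follows from \textit{i)}, since $x$ is $0$-good. Let $i\geq1$ and $R=R_{i-1}$.

Take independent samples of the gas in $D_{\geq x}$ and in $B(x,R)_{\geq x}$. Let $\mathcal C$ be the component of $x$ in the union of all their contours, which is empty if $x$ is not covered. If $\mathcal C\subset B(x,R)$, exchange between the two samples the contours contained in $\mathcal C$. This is a measure preserving involution. Hence the two probabilities that $x$ is uncovered differ by at most the probability that $\mathcal C\not\subset B(x,R)$. On that event $\mathcal C$ contains a self-avoiding path $\pi$ of $R$ sites starting at $x$.

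Fix such a path. By Proposition \ref{ind} at level $n$, its sites which belong to an unstable contour lie in $\bigcup_{l<n}\cD_l$. We count them.
\begin{itemize}
\item For $i\leq l<n$ the path does not meet $\cD_l$, because $j<l$ and $R+m_l\leq R_l$.
\item Since $x$ is $i$-good, (G1) gives $|\pi\cap\cD_{i-1}|\leq Cm_{i-1}^d$.
\item For $l<i-1$ the sites of $\cD_l\setminus\cD_{l+1}$ are $(l+1)$-good. By (G1), any $L_{l+1}$ consecutive sites of $\pi$ include at most $Cm_l^d$ of them.
\end{itemize}
The total is at most $Cm_{i-1}^d+CR\sum_lm_l^d/L_{l+1}\leq R/2$.

So if $\pi\subset\mathcal C$, the stable contours of one of the two samples cover at least $R/4$ sites of $\pi$. A given family of contours is present with probability at most $\prod w(\gamma)$. For each sample the probability of such a covering is therefore at most
\be
e^{-\beta R/16}\prod_{\gamma\cap\pi\neq\emptyset}\big(1+e^{-\beta|\gamma|/4}\big)\,\leq\,e^{-\beta R/16+R}\;.
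\ee
There are at most $3^{dR}$ paths. Thus the two probabilities that $x$ is uncovered differ by at most $e^{-\beta R/20}$. By \textit{i)} both are at least $e^{-\beta R/100}$. Their logarithms therefore differ by at most $e^{-\beta R/25}\leq e^{-R}\leq\tau_i$.
\end{proof}

\begin{corollary}\label{means}
Let $i\leq n\leq k$ and $q\in\cQ_n$. Then $|f^q_n-f^q_i|\leq2L_{i+1}^{-3}$. In particular $|\bar f_k|\leq\frac17$. If moreover $n<k$ and $q\notin\cQ_{n+1}$, then
\be\label{deficit}
f_n^q\,\leq\,\bar f_k-\tfrac12\,L_{n+1}^{-2}\;.
\ee
\end{corollary}

\begin{proof}
Let $n\geq1$ and apply Lemma \ref{local} with $k$ replaced by $n$. It gives $|\psi_0^{q,n}-\psi_0^{q,n-1}|\leq\tau_{n-1}$, unless the origin is $n$-bad or $B(0,R_{n-1})$ contains an $(n-1)$-bad site. By Lemma \ref{prob}, \eqref{rough} and the Cauchy--Schwarz inequality,
\be
|f_n^q-f_{n-1}^q|\,\leq\,\tau_{n-1}+CR_{n-1}^d\big(R_{n-1}^d\,L_n^{-10d}\big)^{1/2}\,\leq\,L_n^{-3}\;.
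\ee
Summing over the levels proves the first claim. A label attaining $\bar f_l$ belongs to $\cQ_{l+1}$, so $\bar f_{l+1}\geq\bar f_l-L_{l+1}^{-3}$ for $l<k$. Hence $\bar f_k\geq\bar f_n-2L_{n+1}^{-3}$, and \eqref{deficit} follows from \eqref{Qk}.
\end{proof}

\section{A Peierls bound at the next scale}\label{sec:step}

In this section we prove Proposition \ref{ind} at level $k+1$. Let $x_0$ be $(k+1)$-good and $q_0\in\cQ_{k+1}$. Let $\gamma_0$ be a $(k+1)$-small contour of type $q_0$ which meets $B(x_0,L_{k+1})$.

Suppose first that $\gamma_0$ is $k$-small, and pick $z\in\gamma_0$. If $z$ is $k$-bad then $\gamma_0\subset B(z,m_k)$. Otherwise the proposition at level $k$ applies. So we assume from now on that $\gamma_0$ is not $k$-small.

For each label $q$ set $n_q\equiv\max\{n\leq k:q\in\cQ_n\}$. A contour of type $q$ is \emph{large} if it is not $n_q$-small. Define
\be
F^q(U)\,\equiv\,\theta^q(U)+\frac1\beta\log\Xi^q_{n_q}(U^\circ)\;.
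\ee

\begin{definition}
A \emph{skeleton} is a labelling whose contours are all large, and which has a single external contour, with the same sites and type as $\gamma_0$. We set
\be
\Gamma\equiv\{x:\eta_x=*\}\;,\qquad U_q\equiv\{x\in\Int\gamma_0:\eta_x=q\}\;.
\ee
\end{definition}

Summing over the small contours gives (see the Appendix)
\be\label{skeleton}
\rho(\gamma_0)\prod_AZ^{q(A)}(A)\,=\,\sum_\eta\ \prod_{\gamma\text{ contour of }\eta}\!\!\rho(\gamma)\ \prod_qe^{\beta F^q(U_q)}\;,
\ee
where $\eta$ runs over the skeletons whose external contour is $\gamma_0$.

Set $W\equiv L_k^{5d+2}$ if there is a $k$-bad site within distance $4|\gamma_0|$ of $\gamma_0$, and $W\equiv0$ otherwise. The next lemma is the main estimate. It is essential that $W$ appears only once, however many contours the skeleton has.

\begin{lemma}\label{key}
For every skeleton and every $q$, both $\xi(\Gamma)$ and $\big|F^q(U_q)-f^q_{n_q}|U_q|\big|$ are at most
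\be\label{E}
\cE\,\equiv\,\frac{|\Gamma|}{L_0}+\sum_{q':\,n_{q'}<k}L_{n_{q'}+1}^{-3}\,|U_{q'}|+W\;.
\ee
\end{lemma}

\begin{proof}
Write $U=U_q$ and $n=n_q$. All sites appearing in the sums below are within distance $4\diam\gamma_0$ of $\gamma_0$, and we consider only such sites. Since $x_0$ is $(k+1)$-good, at most $CL_k^{4d}$ of them are $k$-bad, and $\xi\leq L_k$ within distance $L_k$ of each of them.

Set $c_j\equiv R_j$ for $0\leq j<k$ and $c_k\equiv L_k^{d+1}$. By Lemma \ref{local}, (G2), \eqref{ubound} and \eqref{rough}, at a site of rank $j\geq0$ we have
\be\label{cost}
\xi_x+|\psi_x(D)|+|\psi_x^{q,i}|+|f^q_i|\,\leq\,C\,c_j\qquad\text{for all finite $D$ and all $i\leq n$.}
\ee

\emph{Step 1: the sites where \eqref{cost} is used.} For $0\leq j<k$ set
\be
\Gamma_j\,\equiv\,\Gamma\cup\bigcup_{q':\,n_{q'}\leq j}U_{q'}\;.
\ee
Call a site \emph{costly} if it has rank $k$, or if it has rank $j\in[0,k)$ and is within distance $2L_{j+1}$ of $\Gamma_j$.

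Every component of $\Gamma_j$ contains a contour of diameter larger than $L_{j+1}$. To see this, take a site of the component with maximal first coordinate, and let $y$ be the next site in that direction. Then $y\notin\Gamma_j$. The sites adjacent to $U_{q'}$ lie in $U_{q'}\cup\Gamma$, so the chosen site belongs to a contour $\gamma$, and the label $q'$ of $y$ is the type of $\gamma$. Either $\gamma=\gamma_0$, or $y\in U_{q'}$ and hence $n_{q'}>j$. In both cases $\diam\gamma>L_{j+1}$, since $\gamma$ is large.

So $\Gamma_j$ has at most $|\Gamma|/L_{j+1}$ components. A connected set of $s$ sites is covered by at most $1+2s/L_{j+1}^4$ balls of radius $L_{j+1}^4$. By \eqref{sparse}, the number $N_j$ of costly sites of rank $j<k$ satisfies
\be
N_j\,\leq\,CR_j^d\,\Big(\frac{|\Gamma|}{L_{j+1}}+\frac{|\Gamma_j|}{L_{j+1}^4}\Big)\;.
\ee
Also $N_k\leq CL_k^{4d}$, and $N_k=0$ if $W=0$. Since $R_j^{d+1}\log L_{j+1}\leq L_{j+1}^{1/2}$, we obtain
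\be\label{costly}
\sum_{j=0}^kN_j\,c_j\log L_{j+1}\,\leq\,C\Big(\frac{|\Gamma|}{L_1^{1/2}}+\sum_{q':\,n_{q'}<k}\frac{|U_{q'}|}{L_{n_{q'}+1}^{7/2}}+\frac{W\log L_k}{L_k}\Big)\;.
\ee
For large $L_0$ this is an arbitrarily small multiple of $\cE$. A site of $\Gamma$ which is not costly has $\xi_x\leq\tau_0$. This proves the bound on $\xi(\Gamma)$.

\emph{Step 2: removing the dependence on the domain.} By telescoping,
\be
F^q(U)\,=\,\sum_{x\in U}\psi_x(U^\circ)\;.
\ee
For $x\in U$ let $i(x)$ be the largest $i\leq n$ such that $i=0$ or $B(x,R_{i-1})\subset U^\circ$. If $i(x)<n$, then $x$ is within distance $R_{i(x)}+1$ of $\Gamma$.

If the rank $j$ of $x$ is smaller than $i(x)$, then $|\psi_x(U^\circ)-\psi^{q,n}_x|\leq2\tau_{i(x)}$ by \eqref{loc}. If $j\geq i(x)$, then $x$ is costly. Indeed, for $j<k$, either $i(x)<n$ and $x$ is within distance $R_j+1$ of $\Gamma$, or $n\leq j$ and $x\in\Gamma_j$. Therefore
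\be\label{step2}
\Big|F^q(U)-\sum_{x\in U}\psi_x^{q,n}\Big|\,\leq\,C|\Gamma|\sum_{i<n}R_i^d\,\tau_i+2\tau_n|U|+C\sum_jN_jc_j\;.
\ee
Each term is a small multiple of $\cE$. For the second one with $n=k$ we use $|U|\leq L_{k+1}^d$.

\emph{Step 3: the fluctuations.} By Lemma \ref{dyadic}, the indicator of $U$ is a signed sum of indicators of distinct dyadic cubes. At most $C|\Gamma|/\ell^{d-1}$ of them have side $\ell$, and their sites are within distance $2\ell$ of $\Gamma$. Moreover $\ell^d\leq2(\diam\gamma_0)^d$, so $\ell\leq L_{k+1}$.

Let $b$ be one of these cubes. Set $i=0$ if $\ell\leq L_1$, and otherwise define $i\in[1,k]$ by $\ell\in(L_i,L_{i+1}]$. We claim that
\be\label{cube}
\Big|\sum_{x\in b}\big(\psi^{q,n}_x-f_n^q\big)\Big|\,\leq\,\ell^{\,d-5/4}\,\mathbf 1(i\geq1)+3\,\ell^dL_{i+1}^{-3}+C\sum_{j\geq i}c_j\,\#\{x\in b\text{ of rank }j\}\;.
\ee
If $i<n$, first replace $\psi^{q,n}-f^q_n$ by $\psi^{q,i}-f_i^q$. By \eqref{loc}, Corollary \ref{means} and \eqref{cost}, the error is covered by the last two terms of \eqref{cube}. In all cases it remains to bound the sum over $b$ of $\psi^{q,i'}-f^q_{i'}$, where $i'=\min(i,n)$.

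This sum vanishes if $i=0$. Let $i\geq1$. If $i=k$, or if $b$ contains an $(i+1)$-good site, then (G3) bounds it by $\ell^{\,d-5/4}$. Otherwise all the sites of $b$ have rank at least $i+1$, and we use \eqref{cost}. This proves \eqref{cube}.

A site of rank $j$ counted in \eqref{cube} is costly, because $\ell\leq L_{j+1}$. For the same reason it is counted for at most $C\log L_{j+1}$ cubes. Summing over the cubes,
\be
\Big|\sum_{x\in U}\big(\psi_x^{q,n}-f_n^q\big)\Big|\,\leq\,C\,L_1^{-1/4}\,|\Gamma|+C\sum_jN_j\,c_j\log L_{j+1}\;.
\ee
Together with \eqref{costly} and \eqref{step2}, this concludes the proof.
\end{proof}

\begin{lemma}\label{entropy}
Summing over the skeletons whose external contour is $\gamma_0$,
\be\label{sum}
\sum_\eta\ \prod_{\gamma\neq\gamma_0}e^{-\beta|\gamma|/2}\prod_{q:\,n_q<k}\exp\Big(-\frac\beta4\,L_{n_q+1}^{-2}\,|U_q|\Big)\,\leq\,2\;.
\ee
\end{lemma}

\begin{proof}
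Scan the sites of $\Int\gamma_0$ in lexicographic order, and reveal a whole contour when its first site is reached. Suppose that we reach a site $x$ which lies on no revealed contour. All contours surrounding $x$ are already revealed, and the innermost one determines a label $q$. Then either $x\in U_q$, or $x$ is the first site of a large contour of type $q$.

The sum of $e^{-\beta|\gamma|/2}$ over such contours is at most $\tau_{n_q}$. For $n_q\geq1$ this holds because $|\gamma|>L_{n_q}$, and for $n_q=0$ because $\beta$ is large. If $n_q<k$, the total weight of the choices at $x$ is thus at most
\be
\exp\big(-\tfrac14L_{n_q+1}^{-2}\big)+\tau_{n_q}\,\leq\,1\;.
\ee
If $n_q=k$ it is at most $1+\tau_k$. Hence the left hand side of \eqref{sum} is at most $(1+\tau_k)^{L_{k+1}^d}\leq2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ind}]
We estimate $w(\gamma_0)$ from \eqref{w}. For the denominator, apply Lemma \ref{key} to the skeleton with $U_{q_0}=\Int\gamma_0$. Since $q_0\in\cQ_{k+1}$ and $|\Int\gamma_0|\leq L_{k+1}|\gamma_0|$,
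\be
\frac1\beta\log\prod_AZ^{q_0}(A)\,\geq\,F^{q_0}(\Int\gamma_0)\,\geq\,\bar f_k\,|\Int\gamma_0|-\frac{2|\gamma_0|}{L_0}-W\;.
\ee
For the numerator we use \eqref{skeleton}. By Corollary \ref{means}, every skeleton satisfies
\be
\sum_qf^q_{n_q}|U_q|\,\leq\,\bar f_k\,|\Int\gamma_0|+\frac17\,|\Gamma\setminus\gamma_0|-\frac12\sum_{q:\,n_q<k}L_{n_q+1}^{-2}|U_q|\;.
\ee
The volume terms $\bar f_k|\Int\gamma_0|$ cancel. Moreover $-\theta^{q_0}(\gamma_0)\leq|\gamma_0|/8+\xi(\gamma_0)$. By \eqref{axioms} and Lemma \ref{key}, a skeleton contributes to $w(\gamma_0)$ at most
\be
\exp\Big(-\frac67\beta|\Gamma|-\frac\beta2\sum_{q:\,n_q<k}L_{n_q+1}^{-2}|U_q|+C\beta\,\cE\Big)\;.
\ee
For large $L_0$, the first two terms of $\cE$ are absorbed at the price of replacing $\frac67$ by $\frac34$ and $\frac12$ by $\frac14$. Lemma \ref{entropy} then gives
\be
w(\gamma_0)\,\leq\,2\,\exp\Big(-\frac34\beta|\gamma_0|+C\beta W\Big)\;.
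\ee
If $\gamma_0$ is unstable, it follows that $W\neq0$ and $|\gamma_0|\leq CL_k^{5d+2}$. Hence there is a $k$-bad site $y$ with $\gamma_0\subset B(y,5|\gamma_0|)\subset B(y,m_k)$. This completes the induction.
\end{proof}

\section{A latent heat for the random bond Potts model}\label{sec:potts}

In this section we apply Theorem \ref{contour} to a transition in temperature. Let $(J_e)$ be i.i.d. couplings on the nearest neighbour bonds of $\Z^d$. The quenched pressure of the Potts model with $Q$ states at inverse temperature $\hat\beta$ is
\be
P(\hat\beta)\,\equiv\,\lim_{\Lambda\uparrow\Z^d}\frac1{|\Lambda|}\,\E\log\sum_{\sigma\in\{1,\dots,Q\}^\Lambda}\exp\Big(\hat\beta\sum_{e=\langle x,y\rangle\subset\Lambda}J_e\,\mathbf 1(\sigma_x=\sigma_y)\Big)\;.
\ee

\begin{theorem}\label{potts}
For every $d\geq3$ there exist $Q_0$ and $\varepsilon'>0$ with the following property. If $Q\geq Q_0$, $J_e\geq\frac12$ almost surely and $\E|J_e-1|^M\leq\varepsilon'$, then $P$ is not differentiable at some $\hat\beta>0$.
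\end{theorem}

\begin{proof}
We use the random cluster representation, as in \cite{LMMRS}. A configuration $\alpha$ of open and closed bonds has a factor $v_e=e^{\hat\beta J_e}-1$ for each open bond and a factor $Q$ for each finite cluster. We add a factor $Q^{-1}$ for each site. Give $x$ the label $1$ if all bonds inside $B(x,1)$ are open, the label $2$ if they are all closed, and the label $*$ otherwise. Given the labelling, the undetermined bonds have both ends in the same contour, and the constraints on them factorize over the contours.

We check that the number of clusters is also additive. A site with label $2$ is a cluster by itself. The lexicographically last site of any other finite cluster lies in a contour. For a contour $\gamma$, let $\alpha^\gamma$ agree with $\alpha$ on the bonds inside $\gamma$. Let the bonds touching a component $A$ of $\Z^d\setminus\gamma$ be open in $\alpha^\gamma$ if $q(A)=1$, and closed if $q(A)=2$.

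In both $\alpha$ and $\alpha^\gamma$, the sites of $A$ adjacent to $\gamma$ are joined by open bonds if $q(A)=1$ and are isolated if $q(A)=2$. So the two configurations induce the same partition of $\gamma$ into clusters. A finite cluster of $\alpha^\gamma$ which meets $\gamma$ has its last site in $\gamma$. It contains the corresponding cluster of $\alpha$, which therefore has the same last site. An infinite cluster of $\alpha^\gamma$ corresponds to a cluster of $\alpha$ containing a site later than all those of $\gamma$. Hence the number of finite clusters of $\alpha$ with last site in $\gamma$ equals the number $\kappa$ of finite clusters of $\alpha^\gamma$ which meet $\gamma$. We obtain \eqref{Zq} with
\be
\theta^2_x=0\;,\qquad e^{\beta\theta_x^1}=\frac1Q\prod_{e\ni x}v_e^{1/2}\;,\qquad \rho(\gamma)=\sum_{\alpha^\gamma}Q^{\kappa-|\gamma|}\prod_{x\in\gamma}\ \prod_{e\ni x,\ e\text{ open}}v_e^{1/2}\;.
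\ee

Let $N$ count the pairs $(x,e)$ with $x\in\gamma$ and $e\ni x$ closed, and let $N'$ count those in which $x$ is not isolated. A singleton cluster accounts for $2d$ pairs, and any other finite cluster for at least $2d+1$. For each $x\in\gamma$, the ball $B(x,1)$ contains a site of $\gamma$ with both an open and a closed bond. Thus $N'\geq3^{-d}|\gamma|$ and
\be\label{pottspeierls}
\kappa-\frac N{2d}\,\leq\,-\frac{N'}{2d(2d+1)}\,\leq\,-c_0|\gamma|\;,\qquad c_0\equiv\frac{3^{-d}}{2d(2d+1)}\;.
\ee

For $|t|\leq c_0/16$ set
\be
\hat\beta=\frac{(1+t)\log Q}{d}\;,\qquad\beta=\frac{c_0\log Q}2\;,\qquad h=\Big(\frac{2t}{c_0},\,0\Big)\;.
\ee
For large $Q$ we have $\hat\beta J_e-1\leq\log v_e\leq\hat\beta J_e$. Using \eqref{pottspeierls}, and the bound $2^{d|\gamma|}$ on the number of $\alpha^\gamma$, we obtain \eqref{axioms} with
\be
\xi_x\,=\,C\Big(\frac1{\log Q}+\sum_{e\ni x}|J_e-1|\Big)\;.
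\ee

Fix a small $\delta$ and apply Theorem \ref{contour}. The sets of $t$ for which its conclusion holds with $q=1$ and with $q=2$ are closed and cover $[-c_0/16,c_0/16]$. The first contains the right endpoint and the second the left one. So they have a common point.

The measures $\nu^1_\Lambda$ and $\nu^2_\Lambda$ are induced by random cluster measures with wired and free boundary conditions. The corresponding finite volume Potts pressures are convex in $\hat\beta$ and converge to $P$. Their derivatives are $|\Lambda|^{-1}\sum_e\E\big[J_e\,\mathbf 1(e\text{ open})/(1-e^{-\hat\beta J_e})\big]$, where the expectation includes $\alpha$. At the common point $P$ thus has a subgradient at least $d(1-\delta)/2$ and a subgradient at most $C\sqrt\delta$.
\end{proof}

\appendix
\section{Contours}\label{sec:app}

In this Appendix we recall the facts on contours used above. The geometric ones are standard; see \cite[Chapter 7]{FV} and \cite{Tim}.

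If $\gamma$ is finite and connected and $A$ is a component of its complement, then the set $A\setminus A^\circ$ of sites of $A$ adjacent to $\gamma$ is connected. Hence the label $q(A)$ is well defined. The complements of $A$ and $A^\circ$ are connected. There are at most $C^n$ contours with $n$ sites such that $\gamma\cup\Int\gamma$ contains a given site.

In a labelling equal to $q$ outside $\Lambda^\circ$, the external contours have type $q$, and the sites outside all of them have label $q$. The labelling is specified by its external contours and, for each of their interior components $A$, a labelling equal to $q(A)$ outside $A^\circ$. Consequently
\be\label{ext}
Z^q(\Lambda)\,=\,e^{\beta\theta^q(\Lambda)}\sum_{\{\gamma\}\text{ external}}\ \prod_\gamma\Big(w(\gamma)\prod_Ae^{-\beta\theta^q(A)}Z^q(A)\Big)\;.
\ee
Iterating gives \eqref{polymer}. It also shows that the external contours have the same law under $\nu^q_\Lambda$ and in the hard-core gas. In particular a given $\gamma$ is external with probability at most $w(\gamma)$.

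To obtain \eqref{skeleton}, fix in \eqref{polymer} the large contours which are surrounded by no other large contour, and let $U$ be the part of $\Lambda$ outside them. An $n_q$-small contour cannot surround a large contour of type $q$. So the sum over the remaining contours factorizes into $\Xi^q_{n_q}(U^\circ)$ and a term $\Xi^q(A^\circ)$ for each interior component $A$ of the fixed contours. By \eqref{w},
\be
Z^q(\Lambda)\,=\sum_{\{\gamma\}\text{ large and external}}e^{\beta F^q(U)}\prod_\gamma\Big(\rho(\gamma)\prod_AZ^{q(A)}(A)\Big)\;.
\ee
Iterating this identity inside $\gamma_0$ gives \eqref{skeleton}, since $F^q$ is additive over sets at distance at least $2$.

The last lemma is the coarse graining of \cite{Cha,FFS}.

\begin{lemma}\label{dyadic}
Let $U$ be finite, and let $\Gamma$ contain all the sites outside $U$ which are adjacent to $U$. Then $\mathbf 1_U$ is a sum, with signs $\pm$, of indicators of distinct dyadic cubes. At most $C|\Gamma|/\ell^{d-1}$ of them have side $\ell$. Each of these satisfies $\ell^d\leq2|U|$, and its sites are within distance $2\ell$ of both $U$ and $\Gamma$.
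\end{lemma}

\begin{proof}
Let $U^{(\ell)}$ be the union of the dyadic cubes of side $\ell$ with more than half of their sites in $U$. Then $U^{(1)}=U$, and $U^{(\ell)}$ is empty for large $\ell$. Thus
\be
\mathbf 1_U\,=\,\sum_\ell\big(\mathbf 1_{U^{(\ell)}}-\mathbf 1_{U^{(2\ell)}}\big)\;,
\ee
and each difference is a signed sum over cubes of side $\ell$. If such a cube appears, the dyadic cube of side $2\ell$ containing it has at least $\ell^d/2$ sites in $U$ and at least $\ell^d/2$ sites outside $U$. By the isoperimetric inequality in a cube, that larger cube contains at least $c\,\ell^{d-1}$ sites of $\Gamma$.
\end{proof}

\end{document}
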